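\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}

\title{The fixed point property is not preserved by products of ordered sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}

\begin{abstract}
We construct two partially ordered sets which have the fixed point property, but whose product does not. This settles the general case of the product problem, for which Roddy obtained a positive answer in the finite case. Each example is the Dedekind--MacNeille completion of a bipartite graph, so it becomes a complete lattice when a top and a bottom are adjoined. The examples are quotients of an infinite product of trees, viewed as 2-level partial orders, by groups built from a quaternion algebra. We also obtain an ordered set with the fixed point property whose square does not have it.
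\end{abstract}

\section{Introduction}

A partially ordered set has the {\em fixed point property} if every order-preserving map from it to itself fixes some point. For lattices the property is completely understood: by theorems of Tarski \cite{Tarski} and Davis \cite{Davis}, a lattice has it if and only if it is complete. For other ordered sets it is much harder to recognize, even for those obtained by deleting the top and bottom of a finite lattice, and both combinatorial and topological methods have been brought to bear on it (see \cite{Rival, Baclawski}, and the book \cite{Schroeder1}).

One of the best known questions in the subject is the {\em product problem}: if $P$ and $Q$ have the fixed point property, must $P \times Q$ have it too? Early positive results imposed a stronger property on one factor; see Duffus and Sauer \cite{Duffus}. In 1994 Roddy \cite{Roddy1} proved that the answer is yes for finite ordered sets. It is in fact enough for one of the factors to be finite (see \cite{Schroeder1}), or to have width at most three \cite{Roddy2}. As far as we know the general question, which is discussed in \cite{Schroeder1, Schroeder2}, has remained open, even when every chain in $P$ and $Q$ has a supremum and an infimum. Its analogue for topological spaces has long been known to have a negative answer \cite{Connell}. Indeed Lopez \cite{Lopez} found a counterexample among finite polyhedra, which Roddy's theorem shows cannot be imitated by finite ordered sets.

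In this paper we show that the answer for ordered sets is also negative. Our examples can be described in terms taken from the work of Gray and Truss \cite{Gray}, which develops that of Warren \cite{Warren} on cycle-free partial orders. They view a bipartite graph as a 2-level partial order, and study it through its Dedekind--MacNeille completion. Their graphs are built on a highly symmetrical tree-like structure, which is then discarded, but which can be recovered from the ordering and so governs the automorphisms. In our examples a similar structure controls {\em all} order-preserving maps. Our tree-like structure is a product of cycle-free 2-level partial orders, and it is recovered in two steps, by completing the bipartite graph and then passing to a covering. The other main ingredient is the rigidity theory of Margulis \cite{Margulis}, applied to quaternion groups acting on a product of two trees, of the kind studied in \cite{Mozes, Burger}.

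Section 2 contains the definitions, some lemmas on products of trees, and an outline of the method. In Section 3 we list four conditions on a pair of groups, and show that they give rise to an ordered set with the fixed point property (Theorem \ref{fpp}). We also give a criterion for the product of two such sets not to have it (Theorem \ref{product}). That section is elementary. In Section 4 we find groups meeting all the requirements, and it is only there that results on arithmetic groups are used.

The main result is Theorem \ref{main}. It states that there are Dedekind--MacNeille complete partial orders $P$ and $Q$ of cardinality $2^{\aleph_0}$, in which every non-empty chain has a supremum and an infimum, such that $P$ and $Q$ have the fixed point property and $P \times Q$ does not.

\section{Preliminaries and outline of the construction}

\subsection{Definitions}

Products of partially ordered sets ({\em posets}) are ordered coordinatewise, and maps into a poset are ordered pointwise. We write $x^\uparrow = \{y : y \ge x\}$ and $x^\downarrow = \{y : y \le x\}$. A poset is {\em connected} if any two points are joined by a finite sequence in which consecutive terms are comparable.

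As in \cite{Gray, Warren}, a bipartite graph is viewed as a 2-level poset by choosing one part as the lower level, and letting $x < y$ when $x$ lies in that part and is adjacent to $y$. A poset is {\em $DM$-complete} if every non-empty subset which is bounded above has a supremum, and dually. Adjoining a top and a bottom to such a poset gives a complete lattice. The {\em Dedekind--MacNeille completion} $M^D$ of $M$ is characterized as the $DM$-complete extension of $M$ in which every point is both a supremum and an infimum of non-empty subsets of $M$ (see \cite{Davey}, where the top and bottom are included). We call a poset {\em chain-complete} if every non-empty chain has both a supremum and an infimum.

Order-preserving maps $f, g : Z \to P$ are {\em homotopic} if they are joined by a finite sequence of order-preserving maps in which consecutive terms are comparable \cite{Stong}. An order-preserving surjection $\pi : V \to P$ is a {\em covering} if, for each $x \in V$, it maps $x^\uparrow$ bijectively to $\pi(x)^\uparrow$, and $x^\downarrow$ bijectively to $\pi(x)^\downarrow$. These bijections are then isomorphisms. For if $y, y' \ge x$ and $\pi(y) \le \pi(y')$, then the point of $y^\uparrow$ over $\pi(y')$ lies in $x^\uparrow$, and so equals $y'$. A {\em lift} of $f : Z \to P$ is an order-preserving map $\tilde f : Z \to V$ such that $\pi \tilde f = f$.

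The next two lemmas are standard (see \cite{Abian} for the first, and \cite{Barmak} for coverings of posets).

\begin{lemma}\label{homotopy}
Let $f$ and $g$ be homotopic maps from a chain-complete poset to itself. If $f$ has a fixed point, then so does $g$.
\end{lemma}
\noindent{\bf Proof}: By induction and duality we may suppose that $f \le g$. If $f(x_0) = x_0$ then $x_0 \le g(x_0)$. Let $x_{\alpha+1} = g(x_\alpha)$, and take suprema at limit ordinals. This sequence is increasing, so it is eventually constant, and its final value is fixed by $g$. $\Box$

\begin{lemma}\label{lift}
Let $\pi : V \to P$ be a covering, and let $f : Z \to P$ be order-preserving.

(i) If $Z$ is connected, then two lifts of $f$ which agree at one point are equal.

(ii) If $f$ has a lift, then so does every map homotopic to $f$.
\end{lemma}
\noindent{\bf Proof}: Two lifts which agree at $z$ agree at all points comparable with $z$, which gives (i). For (ii) it suffices to treat a map $g \ge f$. Let $\tilde g(z)$ be the point of $\tilde f(z)^\uparrow$ over $g(z)$. Suppose that $z \le z'$, and let $y$ be the point of $\tilde g(z)^\uparrow$ over $g(z')$. Both $y$ and $\tilde g(z')$ are points of $\tilde f(z)^\uparrow$ over $g(z')$, so $\tilde g(z') = y \ge \tilde g(z)$. $\Box$

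\subsection{Products of cycle-free partial orders}

For a prime $p$, let $T_p$ be the tree of valency $p+1$, with a chosen vertex $o_p$. We view it as a 2-level poset whose minimal points are those at even distance from $o_p$. Let $W = T_2 \times T_3$ and $o = (o_2, o_3)$, and let $d(x,y)$ be the larger of the distances between $x$ and $y$ in the two trees.

For any set $S$, we write $S^*$ for the set of sequences $(s_0, s_1, \ldots)$ in $S$ which take only finitely many values. If $\cal U$ is an ultrafilter on $\mathbb N$ and $s \in S^*$, then $\lim_{\cal U} s$ is the value which $s$ takes on a member of $\cal U$. The map $\lim_{\cal U} : S^* \to S$ is order-preserving if $S$ is a poset, and is a homomorphism if $S$ is a group.

We give $W^*$ the metric $d(v,w) = \max_i d(v_i,w_i)$ and the base point $o^* = (o,o,\ldots)$. Since balls in $W$ are finite, $W^*$ is just the set of bounded sequences. Thus each of $W$ and $W^*$ consists of the points at finite distance from the base point in a product of trees. Let $\rho_n$ be the map which, in each tree, sends a vertex to the nearest vertex at distance at most $n$ from the chosen one.

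\begin{lemma}\label{trees}
Let $V$ be $W$ or $W^*$.

(i) $V$ is connected, and any order-preserving map $f$ from $V$ to $W$ or $W^*$ satisfies $d(f(x),f(y)) \le d(x,y) + 1$.

(ii) Each $\rho_n : V \to V$ is order-preserving. If $n$ is even then $\rho_n \le \rho_{n+1}$, and if $n$ is odd then $\rho_n \ge \rho_{n+1}$.

(iii) $V$ is $DM$-complete and chain-complete. Each point is the supremum of the minimal points below it, and dually.
\end{lemma}
\noindent{\bf Proof}: (i) If $d(x,y) = n$, there is a sequence $x = z_0 \le z_1 \ge z_2 \le \cdots$ with $z_{n+1} = y$. To obtain it, follow the path from $x$ to $y$ in each tree, first waiting for one step if this path begins downwards, and remaining at its end on arrival. The inequality follows since comparable points are at distance at most 1.

(ii) In a tree, $\rho_n$ fixes an edge or collapses it to a point. Where $\rho_n(x)$ and $\rho_{n+1}(x)$ differ, they are adjacent, and are at distances $n$ and $n+1$ from the chosen vertex.

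(iii) In a tree two distinct points have at most one common upper bound, chains have at most two points, and each maximal point is the supremum of its neighbours. So the statements about suprema hold in each coordinate. The coordinatewise supremum of a non-empty set is within distance 1 of each member, so it lies in $V$. Infima are treated dually. $\Box$

\vspace{.1in}

The following lemma says that the product of trees can be recovered from suitable quotients of it.

\begin{lemma}\label{quotient}
Let $V$ be $W$ or $W^*$, and let $\Lambda$ be a group of isometric order-automorphisms of $V$ such that $d(x,\lambda x) > 4$ whenever $x \in V$ and $1 \neq \lambda \in \Lambda$. Let $P = \Lambda \backslash V$ be the set of orbits and $\pi : V \to P$ the natural map, and let $\pi(x) \le \pi(y)$ if $x \le \lambda y$ for some $\lambda \in \Lambda$.

(i) $P$ is a poset and $\pi$ is a covering.

(ii) $P$ is $DM$-complete and chain-complete, and $P = M^D$ where $M$ is the bipartite graph formed by its minimal and maximal points.

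(iii) For any order-preserving $h : P \to P$ there are an order-preserving $f : V \to V$ and a homomorphism $\theta : \Lambda \to \Lambda$ such that $\pi f = h \pi$, and $f(\lambda x) = \theta(\lambda) f(x)$ for all $\lambda$ and $x$.
\end{lemma}
\noindent{\bf Proof}: (i) The relation is clearly reflexive and transitive. If $x \le \lambda y$ and $y \le \mu x$, then $x \le \lambda y \le \lambda\mu x$, so $\lambda\mu = 1$ and $x = \lambda y$. By definition $\pi$ maps $x^\uparrow$ onto $\pi(x)^\uparrow$, and it is injective there since $x^\uparrow$ has diameter at most 2. The same applies to $x^\downarrow$.

(ii) A non-empty subset of $\pi(y)^\downarrow$ has the form $\pi(S)$ with $S \subseteq y^\downarrow$. Let $\pi(z)$ be any upper bound for it, and for $s \in S$ choose $\lambda_s$ with $s \le \lambda_s z$. Then $d(\lambda_s z, \lambda_t z) \le 4$ for $s, t \in S$, so all the $\lambda_s$ are equal, and $\pi(\sup S) \le \pi(z)$. Hence $\pi(\sup S)$ is the supremum of $\pi(S)$. Together with its dual and Lemma \ref{trees}(iii), this shows that $P$ is $DM$-complete and equals $M^D$. If $C$ is a chain containing $\pi(x)$, then $C \cap \pi(x)^\uparrow$ is the image of a chain in $x^\uparrow$. So $C$ is bounded above, and therefore has a supremum. Dually, it has an infimum.

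(iii) Let $x_0$ be the base point of $V$, and choose $y_0$ over $h\pi(x_0)$. By Lemma \ref{trees}(ii) the ball $V_n = \rho_n(V)$ is connected, and the restriction of $h\pi$ to $V_n$ is homotopic to a constant map. So this restriction has a lift, by Lemma \ref{lift}(ii), and after composing with a member of $\Lambda$ we may suppose that the lift takes $x_0$ to $y_0$. By Lemma \ref{lift}(i) these lifts extend one another, and their union $f$ is a lift of $h\pi$. For $\lambda \in \Lambda$ the map $f\lambda$ is another lift of $h\pi$, so it equals $\theta(\lambda) f$ for a unique $\theta(\lambda) \in \Lambda$. Uniqueness implies that $\theta$ is a homomorphism. $\Box$

\subsection{Outline of the method}

Suppose that we have finite posets $D$ and $E$, and two finite posets $R$ and $S$, each of which covers both $D$ and $E$. We require two things of them.

(I) Apart from maps homotopic to a constant, the only map $R \to D$ is the given one and the only map $R \to R$ is the identity, and similarly for $S$ and $E$.

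(II) The images of $R$ and $S$ in $D \times E$ are disjoint.

A point of our first poset $P$ is a sequence in $D$ together with a lift of it to $R$, where two lifts are identified if they differ in only finitely many places. Such a point behaves like a queue. We may insert any point of $D$ at the front, because no lift has to be chosen for a single term. We may also read off a point of $R$, and hence of $E$, by taking a limit along a non-principal ultrafilter. The second poset $Q$ is formed in the same way from $E$ and $S$.

In $P \times Q$ we can feed each queue with the output of the other, and a fixed point of this map would contradict (II). A version of (I) for infinitely many variables will show that nothing similar can be done in one factor alone. In the proofs we work throughout in $W^*$, the four finite posets being quotients of $W$.

\section{Completions with the fixed point property}

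\begin{assumption}\label{standing}
In this section $\Gamma \le \Delta \le {\rm Aut}(T_2) \times {\rm Aut}(T_3)$ are groups of graph automorphisms. The members of $\Gamma$ preserve the levels of both trees, and $d(x, \gamma x) > 4$ whenever $x \in W$ and $1 \neq \gamma \in \Gamma$.
\end{assumption}

A level-preserving automorphism of a tree which has finite order fixes a vertex, so $\Gamma$ is torsion-free. The members of $\Delta$ are isometries of $W$, but they need not preserve its ordering.

\subsection{Rigid pairs}

\begin{definition}\label{rigid}
A pair $(G,H)$ of groups with $H \le G \le \Gamma$ is {\em rigid} if the following hold:

(R1) $H$ has finitely many orbits on $W$, and is transitive on the edges of each of $T_2$ and $T_3$;

(R2) every non-trivial homomorphism $H \to \Gamma$ has the form $\gamma \mapsto \delta\gamma\delta^{-1}$ for some $\delta \in \Delta$;

(R3) if $\delta \in \Delta$ preserves the levels of both trees and $\delta H \delta^{-1} \le G$, then $\delta \in G$;

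(R4) if $g \in G$ and $gHg^{-1} \le H$, then $g \in H$.
\end{definition}

Since $\Gamma$ acts freely on $W$, (R1) implies that $H$ has finite index in $\Gamma$. We first show that a point of $W$ is determined by the distances through which it is moved by $H$.

\begin{lemma}\label{displacement}
Suppose that $H$ satisfies (R1). If $x, y \in W$ and $d(y,\gamma y) \le d(x,\gamma x) + 1$ for all $\gamma \in H$, then $x = y$. Furthermore, $H$ has trivial centralizer in $\Delta$.
\end{lemma}
\noindent{\bf Proof}: Suppose that the coordinates $x_p$ and $y_p$ in $T_p$ differ, where $\{p,q\} = \{2,3\}$. Let $e$ be the first edge of the path from $x_p$ to $y_p$. The group $H$ has finitely many orbits on pairs consisting of an edge of $T_p$ and a vertex of $T_q$, so the stabilizer $H_e$ has finitely many orbits on $T_q$. Choose an even $n > 0$ such that every vertex of $T_q$ is within distance $n$ of the orbit $H_e x_q$.

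Take a path of length $n+1$ in $T_p$ which starts at $x_p$ and does not use $e$. Let $e'$ be its last edge, and $x'$ its vertex at distance $n$ from $x_p$. Choose $\gamma_0 \in H$ with $\gamma_0 e = e'$, and $\sigma \in H_e$ with $d(\sigma x_q, \gamma_0^{-1} x_q) \le n$, and let $\gamma = \gamma_0\sigma$. Then $d(x_q, \gamma x_q) \le n$. Also $\gamma e = e'$, and $\gamma x_p = x'$ since $\gamma$ preserves levels. Hence $d(x,\gamma x) = n$. But the path from $y_p$ to $\gamma y_p$ passes through $e$, then from $x_p$ to $x'$, and then through $e'$. So $d(y,\gamma y) \ge n+2$, a contradiction.

If $\delta$ centralizes $H$, then $d(\delta x, \gamma\delta x) = d(x,\gamma x)$ for all $\gamma \in H$, so $\delta x = x$ for every $x$. $\Box$

\begin{prop}\label{coordinates}
Let $(G,H)$ be rigid, let $\theta : H^* \to G$ be a non-trivial homomorphism, and let $f : W^* \to W$ be an order-preserving map such that $f(\lambda w) = \theta(\lambda) f(w)$ for all $\lambda \in H^*$ and $w \in W^*$. Then there are $g \in G$ and an ultrafilter $\cal U$ on $\mathbb N$, possibly principal, such that for all $\lambda$ and $w$,
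\[
\theta(\lambda) = g \, ({\textstyle\lim_{\cal U}} \lambda) \, g^{-1} \quad \mbox{and} \quad f(w) = g \, {\textstyle\lim_{\cal U}} w .
\]
\end{prop}
\noindent{\bf Proof}: The ultrafilter is found by a familiar argument (compare \cite{Bergman}). For $S \subseteq {\mathbb N}$ and $\gamma \in H$, let $\gamma_S$ be the sequence equal to $\gamma$ on $S$ and to 1 elsewhere. These sequences generate $H^*$. Define $\theta_S : H \to G$ by $\theta_S(\gamma) = \theta(\gamma_S)$, and let $\cal U$ be the family of sets $S$ for which $\theta_S$ is non-trivial. Thus $\cal U$ is not empty.

If $S$ and $S'$ are disjoint, then the images of $\theta_S$ and $\theta_{S'}$ commute, and $\theta_{S \cup S'}(\gamma) = \theta_S(\gamma)\theta_{S'}(\gamma)$. By (R2) and Lemma \ref{displacement}, at most one of $S$ and $S'$ lies in $\cal U$. Hence $S \cup S' \in {\cal U}$ if and only if exactly one of them does. It follows that $\cal U$ is an ultrafilter, and that $\theta_S = \theta_{\mathbb N}$ for all $S \in {\cal U}$. By (R2), $\theta_{\mathbb N}$ is conjugation by some $\delta \in \Delta$, and so $\theta(\lambda) = \delta (\lim_{\cal U} \lambda) \delta^{-1}$ for all $\lambda \in H^*$.

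Now take $w \in W^*$, and let $x = \lim_{\cal U} w$, $y = \delta^{-1} f(w)$ and $S = \{i : w_i = x\} \in {\cal U}$. For $\gamma \in H$ we have $f(\gamma_S w) = \delta\gamma y$, so by Lemma \ref{trees}(i),
\[
d(y,\gamma y) = d(f(w), f(\gamma_S w)) \le d(w, \gamma_S w) + 1 = d(x,\gamma x) + 1 .
\]
By Lemma \ref{displacement}, $y = x$. Thus $f(w) = \delta \lim_{\cal U} w$ for all $w$. Applying this to constant sequences, we see that $\delta$ preserves the ordering of $W$, and hence the levels of both trees. Since $\delta H \delta^{-1} \le G$, (R3) gives $\delta \in G$. $\Box$

\subsection{The posets $P(G,H)$}

For $H \le G \le \Gamma$ we define
\[
\Lambda(G,H) = \{\lambda \in G^* : \lambda_i \in H \mbox{ for all but finitely many } i\}, \qquad P(G,H) = \Lambda(G,H) \backslash W^* .
\]
By Assumption \ref{standing}, Lemma \ref{quotient} applies to this quotient.

\begin{theorem}\label{fpp}
If $(G,H)$ is rigid, then $P(G,H)$ has the fixed point property.
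\end{theorem}
\noindent{\bf Proof}: Write $\Lambda = \Lambda(G,H)$ and $P = P(G,H)$, and let $h : P \to P$ be order-preserving. Take $f$ and $\theta$ as in Lemma \ref{quotient}(iii), and let $f_i : W^* \to W$ and $\theta_i : \Lambda \to G$ be their coordinates. Let $J$ be the set of $i$ for which $\theta_i$ is trivial.

Every member of $\Lambda$ has a positive power in $H^*$, and $G$ is torsion-free. So if $i \notin J$, then $\theta_i$ is non-trivial on $H^*$. Proposition \ref{coordinates} then gives $g_i \in G$ such that
\begin{equation}\label{base}
f_i(o^*) = g_i o \quad \mbox{and} \quad \theta_i(\gamma,\gamma,\ldots) = g_i \gamma g_i^{-1} \mbox{ for all } \gamma \in H .
\end{equation}
For $i \in J$ we let $g_i = 1$.

\vspace{.1in}

\noindent{\bf Stage 1}: Contracting the coordinates in $J$.

Define $f^{(n)} : W^* \to W^*$ by letting its $i$th coordinate be $\rho_n f_i$ if $i \in J$, and $f_i$ otherwise. This map is order-preserving. Since $\theta_i$ is trivial for $i \in J$, it satisfies $f^{(n)}(\lambda w) = \theta(\lambda) f^{(n)}(w)$ for all $\lambda \in \Lambda$. It therefore induces an order-preserving map $h^{(n)} : P \to P$, and $h^{(n)}$ is comparable with $h^{(n+1)}$ by Lemma \ref{trees}(ii).

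Let $F$ be a finite set of representatives for the orbits of $H$ on $W$. By Lemma \ref{trees}(i), there is $m$ such that all points of $f(F^*)$ are within distance $m$ of $o^*$. Any $w \in W^*$ can be written as $\lambda w'$ with $\lambda \in H^*$ and $w' \in F^*$, and then $f_i(w) = f_i(w')$ for $i \in J$. Hence $f^{(m)} = f$, and so $h$ is homotopic to $h^{(0)}$.

\vspace{.1in}

\noindent{\bf Stage 2}: Finding a fixed point of $h^{(0)}$.

We have $f^{(0)}(o^*) = (g_0 o, g_1 o, \ldots)$. This sequence takes finitely many values and $\Gamma$ acts freely, so $(g_i) \in G^*$. Suppose that a value $g \neq 1$ occurs infinitely often in $(g_i)$. For each $\gamma \in H$, (\ref{base}) shows that $g\gamma g^{-1}$ occurs infinitely often in $\theta(\gamma,\gamma,\ldots)$. As this sequence lies in $\Lambda$, we deduce that $g \gamma g^{-1} \in H$. By (R4), $g \in H$. Therefore $(g_i) \in \Lambda$, which means that $h^{(0)}$ fixes the orbit of $o^*$.

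Since $P$ is chain-complete, Lemma \ref{homotopy} now provides a fixed point of $h$. $\Box$

\subsection{A map of the product with no fixed point}

\begin{theorem}\label{product}
Let $H \le G$ and $K \le G'$ be subgroups of $\Gamma$. Suppose that $H \le G'$, and that $cKc^{-1} \le G$ for some $c \in \Gamma$ which does not lie in the set $GG'$. Then $P(G,H) \times P(G',K)$ does not have the fixed point property.
\end{theorem}
\noindent{\bf Proof}: Let $\lim$ denote the limit along a fixed non-principal ultrafilter. Define an order-preserving map $\Phi$ from $W^* \times W^*$ to itself by
\[
\Phi(w,v) = \big( (c \lim v, \, w_0, w_1, \ldots), \; (\lim w, \, v_0, v_1, \ldots) \big).
\]
Let $\lambda \in \Lambda(G,H)$ and $\mu \in \Lambda(G',K)$. Since the ultrafilter is non-principal, $\lim \lambda \in H$ and $\lim \mu \in K$. By hypothesis, therefore,
\[
\lambda' = (c (\lim \mu) c^{-1}, \lambda_0, \lambda_1, \ldots) \in \Lambda(G,H), \qquad \mu' = (\lim \lambda, \mu_0, \mu_1, \ldots) \in \Lambda(G',K).
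\]
As $\Phi(\lambda w, \mu v) = (\lambda',\mu')\Phi(w,v)$, the map $\Phi$ induces an order-preserving map from $P(G,H) \times P(G',K)$ to itself.

Suppose that this fixes the point represented by $(w,v)$, and let $x = \lim w$ and $y = \lim v$. Comparing coordinates, we find that $cy, w_0, w_1, \ldots$ all lie in one $G$-orbit, and that $x, v_0, v_1, \ldots$ all lie in one $G'$-orbit. Now $x$ is one of the $w_i$ and $y$ is one of the $v_i$, so $x = gcy$ and $y = g'x$ for some $g \in G$ and $g' \in G'$. Thus $gcg'$ fixes $x$. Since $\Gamma$ acts freely, $gcg' = 1$, contrary to $c \notin GG'$. $\Box$

\section{Arithmetic examples, and conclusions}

It remains to find two rigid pairs to which Theorem \ref{product} applies. We first arrange the required pattern of subgroups in a finite group, and then pull it back to an arithmetic group.

\subsection{Two finite groups}

We use the classical fact that if $r$ is a prime and $r \equiv 1 \pmod 5$, then ${\rm PSL}_2(r)$ has a subgroup isomorphic to the alternating group ${\rm Alt}(5)$ \cite[II.8.27]{Huppert}.

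\begin{lemma}\label{icosahedral}
For such a prime $r$, any subgroup $I \cong {\rm Alt}(5)$ of ${\rm PSL}_2(r)$ is its own normalizer in ${\rm PGL}_2(r)$, and fixes no point of the projective line.
\end{lemma}
\noindent{\bf Proof}: In ${\rm PGL}_2(r)$, point stabilizers and centralizers of non-trivial elements are soluble. So $I$ fixes no point and has trivial centralizer, and its normalizer is $I$ or a copy of ${\rm Sym}(5)$. In ${\rm Sym}(5)$ an element of order 5 is conjugate to its square. This is false in ${\rm PGL}_2(r)$, where conjugation preserves the ratio of the eigenvalues up to inversion. $\Box$

\begin{lemma}\label{finite}
The group $\Sigma = {\rm PSL}_2(31)$ has subgroups $L \le A$ and $L' \le A'$ and an element $u$ such that

(i) $L$ and $L'$ are self-normalizing, and neither fixes a point of the projective line;

(ii) for $s \in \Sigma$, if $sLs^{-1} \le A$ then $s \in A$, and if $sL's^{-1} \le A'$ then $s \in A'$;

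(iii) $L \le A'$, $uL'u^{-1} \le A$, and $u \notin AA'$.
\end{lemma}
\noindent{\bf Proof}: The order of $\Sigma$ is $2^5 \cdot 3 \cdot 5 \cdot 31$. Let $A$ be the stabilizer of the set $\{0,\infty\}$. It consists of the maps $z \mapsto az$ and $z \mapsto -a/z$ with $a$ a non-zero square, so it is dihedral of order 30.

Let $k$ be 3 or 5. The subgroup of order $k$ in $A$ is a Sylow subgroup of $\Sigma$. Its only fixed points are $0$ and $\infty$, so its normalizer is $A$. Since 15 is odd, the dihedral subgroups of order $2k$ in $A$ are conjugate in $A$ and self-normalizing in $A$. Consequently the dihedral subgroups of order $2k$ in $\Sigma$ are conjugate in $\Sigma$ and self-normalizing in $\Sigma$. They fix no point, because point stabilizers have odd order. In ${\rm Alt}(5)$ the dihedral subgroups of order $2k$ also form one conjugacy class, being the normalizers of the Sylow $k$-subgroups.

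Let $L \le A$ be dihedral of order 6. By conjugacy we may choose $A' \cong {\rm Alt}(5)$ containing $L$. Let $L' \le A'$ be dihedral of order 10, and choose $u$ with $uL'u^{-1} \le A$. We have proved (i). If $sLs^{-1} \le A$, then $sLs^{-1} = aLa^{-1}$ for some $a \in A$, so $a^{-1}s \in L$ and $s \in A$. The same argument applies to $L'$ and $A'$, giving (ii).

Finally, suppose that $u = aa'$ with $a \in A$ and $a' \in A'$. Then $A \cap A'$ contains both $L$ and $a'L'a'^{-1}$, so its order is divisible by 30, and $A \le A'$. This is impossible, as ${\rm Alt}(5)$ has no element of order 15. $\Box$

\subsection{Quaternion groups acting on trees}

Let $\mathbb B$ be the quaternion algebra over $\mathbb Q$ which is ramified precisely at 13 and $\infty$, and let $\cal O$ be a maximal order in it (see \cite{Voight} for background). `Norm' and `trace' mean reduced norm and reduced trace. The norm is positive definite. The algebra ${\mathbb B} \otimes {\mathbb Q}_{13}$ is a division algebra, and ${\cal O} \otimes {\mathbb Z}_{13}$ consists of its elements of integral norm. For each prime $r \neq 13$ we identify ${\cal O} \otimes {\mathbb Z}_r$ with $M_2({\mathbb Z}_r)$, so that the norm becomes the determinant.

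Let $\Delta = {\mathbb B}^\times/{\mathbb Q}^\times$. For $r \neq 13$ this embeds in ${\rm PGL}_2({\mathbb Q}_r)$, which acts faithfully on $T_r$, viewed as the tree of homothety classes of lattices in ${\mathbb Q}_r^2$ \cite[II.1]{Serre}. We take $o_r$ to be the class of ${\mathbb Z}_r^2$. Its stabilizer is ${\rm PGL}_2({\mathbb Z}_r)$, which acts on the neighbours of $o_r$ as on the projective line modulo $r$. An element preserves the levels of $T_r$ if and only if its determinant has even valuation, and ${\rm SL}_2({\mathbb Q}_r)$ is transitive on edges, with open stabilizers.

Write $N$ for the group of elements of norm 1 in ${\cal O}[1/6]$, and $\Gamma_0 = N/\{\pm 1\}$ for its image in $\Delta$. For each prime $r \notin \{2,3,13\}$, reduction modulo $r$ gives a homomorphism $\Gamma_0 \to {\rm PSL}_2(r)$.

The algebraic group ${\rm SL}_1({\mathbb B})$ is simply connected, absolutely almost simple, and anisotropic over $\mathbb Q$. Its ranks over $\mathbb R$, ${\mathbb Q}_2$ and ${\mathbb Q}_3$ are 0, 1 and 1, with sum 2, and $N$ is a $\{\infty,2,3\}$-arithmetic subgroup of it. We may therefore use the following cases of well-known theorems.

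\begin{theorem}\label{quoted}
(i) {\rm (Cocompactness, \cite[Chapter 5]{Platonov})} $N$ is a cocompact lattice in ${\rm SL}_2({\mathbb Q}_2) \times {\rm SL}_2({\mathbb Q}_3)$, and so has finitely many orbits on $W$.

(ii) {\rm (Strong approximation, \cite[Theorem 7.12]{Platonov})} For each $p \in \{2,3\}$, $N$ is dense in ${\rm SL}_2({\mathbb Q}_p) \times \prod_{r \neq 2,3,13} {\rm SL}_2({\mathbb Z}_r)$.

(iii) {\rm (Normal subgroup theorem, \cite[Chapter VIII]{Margulis})} If $N_1$ has finite index in $N$, then every normal subgroup of $N_1$ has finite index or is contained in $\{\pm 1\}$.

(iv) {\rm (Superrigidity, \cite[Chapter VIII]{Margulis})} If $N_1$ has finite index in $N$, then every homomorphism $N_1 \to \Delta$ whose image is Zariski dense in the adjoint group ${\rm PGL}_1({\mathbb B})$ is the restriction of an epimorphism ${\rm SL}_1({\mathbb B}) \to {\rm PGL}_1({\mathbb B})$ of algebraic groups over $\mathbb Q$.
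\end{theorem}

By Dirichlet's theorem there is a prime $\ell > 10^4$ with $\ell \equiv 1 \pmod 5$ and $\ell \equiv 2 \pmod{13}$. By quadratic reciprocity, 13 is not a square modulo $\ell$. Choose a subgroup $I \cong {\rm Alt}(5)$ of ${\rm PSL}_2(\ell)$, and let $\Gamma$ be its inverse image in $\Gamma_0$.

\begin{lemma}\label{free}
The groups $\Gamma$ and $\Delta$ satisfy Assumption \ref{standing}.
\end{lemma}
\noindent{\bf Proof}: Elements of norm 1 preserve levels. Suppose that $b \in N \setminus \{\pm 1\}$ represents a member of $\Gamma$ which moves some point of $W$ through a distance at most 4. Let $t \in {\mathbb Z}[1/6]$ be its trace. Since the norm is positive definite, $|t| < 2$.

For $p = 2, 3$ there is a lattice in ${\mathbb Q}_p^2$ relative to which $b$ has elementary divisors $p^{-j}$ and $p^j$, where $2j \le 4$ is the distance through which its class is moved. Then $p^2 b$ maps this lattice into itself, so $p^2 t \in {\mathbb Z}_p$. Hence $m = 36t$ is an integer, and $|m| < 72$.

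The image of $b$ in $I$ has order 1, 2, 3 or 5. Accordingly one of $t \pm 2$, $t$, $t \pm 1$ and $t^2 \pm t - 1$ vanishes modulo $\ell$, so $\ell$ divides one of the integers
\[
m \pm 72, \quad m, \quad m \pm 36, \quad m^2 \pm 36m - 1296 .
\]
All of these have absolute value less than $10^4$, so one of them is zero. As $t$ is rational and $|t| < 2$, it follows that $t$ is $0$ or $\pm 1$. Thus ${\mathbb Q}(b)$ is isomorphic to ${\mathbb Q}(\sqrt{-1})$ or ${\mathbb Q}(\sqrt{-3})$. But 13 splits in both these fields, so ${\mathbb B} \otimes {\mathbb Q}_{13}$ has zero divisors, a contradiction. $\Box$

\vspace{.1in}

By Theorem \ref{quoted}(ii), reduction modulo 31 maps $\Gamma$ onto $\Sigma$. With the notation of Lemma \ref{finite}, let $G$, $H$, $G'$ and $K$ be the inverse images in $\Gamma$ of $A$, $L$, $A'$ and $L'$ respectively.

\begin{prop}\label{pairs}
The pairs $(G,H)$ and $(G',K)$ are rigid.
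\end{prop}
\noindent{\bf Proof}: We give the proof for $(G,H)$. It uses only parts (i) and (ii) of Lemma \ref{finite}, so it applies equally to $(G',K)$.

Let $N_1$ be the inverse image of $H$ in $N$. It is defined by congruence conditions modulo $\ell$ and 31, so it has finite index. By Theorem \ref{quoted}(ii), $N_1$ is dense in each of ${\rm SL}_2({\mathbb Q}_2)$ and ${\rm SL}_2({\mathbb Q}_3)$. By the same result, the image of $H$ modulo a prime $r \notin \{2,3,13\}$ is $I$ if $r = \ell$, is $L$ if $r = 31$, and is ${\rm PSL}_2(r)$ otherwise. In particular, $H$ has no soluble subgroup of finite index.

(R1) There are finitely many orbits on $W$ by Theorem \ref{quoted}(i), and transitivity on edges follows from density.

(R2) Let $\theta : H \to \Gamma$ be non-trivial. Its image is infinite since $\Gamma$ is torsion-free, so $\theta$ is injective by Theorem \ref{quoted}(iii). Every proper Zariski closed subgroup of ${\rm PGL}_2$ has a soluble subgroup of finite index, so $\theta(H)$ is Zariski dense. By Theorem \ref{quoted}(iv), the composite $N_1 \to H \to \Delta$ extends to an epimorphism ${\rm SL}_1({\mathbb B}) \to {\rm PGL}_1({\mathbb B})$. Its kernel is the centre, so $\theta$ is the restriction of an automorphism of ${\rm PGL}_1({\mathbb B})$ defined over $\mathbb Q$. This adjoint group is its own automorphism group, and its group of rational points is $\Delta$. Hence $\theta$ is conjugation by a member of $\Delta$.

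(R3) Suppose that $\delta \in \Delta$ preserves the levels of $T_2$ and $T_3$, and that $\delta H \delta^{-1} \le G$. Let $r \notin \{2,3,13\}$ be prime. The group $H$ fixes $o_r$, but by Lemmas \ref{icosahedral} and \ref{finite}(i) and the description of its image modulo $r$, it fixes no neighbour of $o_r$. So $o_r$ is its only fixed vertex in $T_r$. Since $G$ fixes $o_r$, the group $H$ fixes $\delta^{-1} o_r$, and therefore $\delta o_r = o_r$.

Choose $b \in {\mathbb B}^\times$ representing $\delta$. After multiplying by a rational number, we may suppose that $b \in {\rm GL}_2({\mathbb Z}_r)$ for all $r \notin \{2,3,13\}$. We may also suppose that its norm has valuation 0 or 1 at 13, and, since $\delta$ preserves levels, valuation 0 at both 2 and 3. The norm is positive, so it is now 1 or 13.

The image of $b$ in ${\rm PGL}_2(\ell)$ normalizes $I$, because $H$ and $G$ both have image $I$. By Lemma \ref{icosahedral} it lies in $I$, and hence in ${\rm PSL}_2(\ell)$. So the norm of $b$ is a square modulo $\ell$, and must be 1. This also gives $b \in {\cal O} \otimes {\mathbb Z}_{13}$. Thus $b \in N$ and $\delta \in \Gamma$. Reducing modulo 31 and using Lemma \ref{finite}(ii), we conclude that $\delta \in G$.

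(R4) If $g \in G$ and $gHg^{-1} \le H$, then the image of $g$ in $\Sigma$ normalizes $L$. It therefore lies in $L$, and $g \in H$. $\Box$

\subsection{The main result}

\begin{theorem}\label{main}
There are posets $P$ and $Q$ of cardinality $2^{\aleph_0}$ such that $P$ and $Q$ have the fixed point property but $P \times Q$ does not. Each of them is chain-complete, and is the Dedekind--MacNeille completion of a bipartite graph.
\end{theorem}
\noindent{\bf Proof}: Let $P = P(G,H)$ and $Q = P(G',K)$. They have the fixed point property by Proposition \ref{pairs} and Theorem \ref{fpp}, and the final assertion is Lemma \ref{quotient}(ii). Choose $c \in \Gamma$ whose image in $\Sigma$ is $u$. By Lemma \ref{finite}(iii) we have $H \le G'$, $cKc^{-1} \le G$ and $c \notin GG'$. So by Theorem \ref{product}, $P \times Q$ does not have the fixed point property.

Finally, $|W^*| = 2^{\aleph_0}$. If $x < y$ in $W$, then distinct members of $\{x,y\}^*$ are at distance 1 and so lie in distinct orbits. Hence $|P| = |Q| = 2^{\aleph_0}$. $\Box$

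\begin{corollary}\label{square}
There is a poset $Z$ with the fixed point property such that $Z \times Z$ does not have it.
\end{corollary}
\noindent{\bf Proof}: Form $Z$ from disjoint copies of $P$ and $Q$ by identifying a minimal point of $P$ with a minimal point of $Q$, and call the resulting point $z$. Sending $Q$ to $z$ gives an order-preserving retraction $\rho : Z \to P$, and there is a similar retraction to $Q$.

Let $h : Z \to Z$ be order-preserving, and suppose by symmetry that $h(z) \in P$. There is $x \in P$ with $\rho h(x) = x$. If $h(x) \notin P$, then $x = z$, a contradiction. So $h(x) = x$, and $Z$ has the fixed point property. On the other hand $P \times Q$ is a retract of $Z \times Z$, and the fixed point property passes to retracts. $\Box$

\subsection{Conclusions}

A product of complete lattices is complete, and so has the fixed point property. Theorem \ref{main} shows that products already fail to preserve the property in the class of complete lattices with top and bottom removed. Both our factors have infinite chains and infinite antichains. Indeed, if $x < y$ with $x$ minimal and $y$ maximal, then $[x,y]$ is isomorphic to the power set of $\mathbb N$. In the terminology of \cite{Gray}, this is the interval of the underlying bipartite graph.

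The construction does not decide the product problem for countable posets, for posets of finite height, or for posets of finite width greater than three. In particular, the passage to a countable substructure which is carried out in \cite{Gray} does not apply directly here, since chain-completeness is needed in the last step of the proof of Theorem \ref{fpp}.

\end{document}
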